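\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sing}{sing}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\SS{\mathcal S}
\def\KF{K\mathcal F}
\def\NF{N\mathcal F}
\def\dd{\mathrm d}

\begin{document}

\title{Small Invariant Curves of Liouvillian Integrable Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a foliation of degree $d\ge2$ on the projective plane with a Liouvillian first integral has an invariant algebraic curve of degree less than $12(d^3-1)$, even when it has a rational first integral. When it has none, we lower the bound $12(d-1)$ of Cousin, Lins Neto and Pereira to $6(d-1)$ (to $20$ if $d=4$). For foliations which are not virtually transversely Euclidean we lower their bound $6(d-1)$ to $2(d-1)$. We also construct, for every odd $d\ge 3$, Liouvillian integrable foliations whose only invariant algebraic curve has degree $2d$.
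\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Poincar\'e \cite{Poincare} reduced the algebraic integration of a polynomial differential equation in the plane to the search for a bound on the degree of its solutions. The degree of the equation does not provide such a bound, not even together with the analytic type of the singularities, as Lins Neto showed in \cite{LN}. It is more promising to ask only for \emph{one} algebraic solution of small degree. For a foliation $\F$ on $\P^2=\P^2_\C$ we write
\[
 \delta(\F)=\min\{\deg C \ :\ C\subset \P^2 \text{ is an $\F$-invariant algebraic curve}\}.
\]

Following a suggestion of Painlev\'e, Cousin, Lins Neto and Pereira \cite{CLP} studied this number for foliations with a Liouvillian first integral. By Singer's theorem \cite{Singer} these are the transversely affine foliations. Among them, one calls \emph{virtually transversely Euclidean} those which are defined by a closed rational $1$-form after a generically finite pull-back. The main theorem of \cite{CLP} concerns a transversely affine foliation of degree $d\ge 2$ \emph{without rational first integral}. It states that $\delta(\F)\le 12(d-1)$, and that $\delta(\F)\le 6(d-1)$ if $\F$ is not virtually transversely Euclidean. In this paper we improve both constants, and we remove the hypothesis on rational first integrals at the price of a cubic bound.

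\subsection{Foliations without rational first integral}

\begin{THM}\label{THM:A}
Let $\F$ be a foliation of degree $d\ge2$ on $\P^2$ which has a Liouvillian first integral and no rational first integral. Then
\[
 \delta(\F)\le 6(d-1)\quad\text{if } d\neq4, \qquad\qquad \delta(\F)\le 20\quad\text{if } d=4.
\]
If $\F$ is not virtually transversely Euclidean, then $\delta(\F)\le 2(d-1)$.
\end{THM}

The overall plan comes from \cite{CLP}. The structure theorem of \cite{CP,LPT} leaves two cases, and in the virtually Euclidean one we look for logarithmic $1$-forms on a cyclic covering which vanish on the invariant curves. In \cite{CLP} such forms are multiplied until the product is invariant under the Galois group, and the number $12$ comes from a variant of a combinatorial result of Speyer. Here we use one eigenform at a time, and compare its fractional vanishing orders with the exponents of the integrating factor. In the remaining case, that of pull-backs of Riccati foliations, we gain by taking into account the points where the integrating factor is not algebraic.

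\subsection{Foliations with a rational first integral}
The authors of \cite{CLP} conjectured that $\delta(\F)$ is bounded in terms of $d$ for algebraically integrable foliations as well. They proved linear bounds when the Kodaira dimension is $0$ or $1$. For non-isotrivial fibrations of genus $g\ge2$, Pereira and Svaldi \cite{PS} bounded the degree of the general leaf in terms of $d$ and $g$. Recently Huang, Liu and Zhang \cite{HLZ} showed that algebraic integrability is decidable. Their estimates depend on the number of singularities of a reduced model and on their quotients of eigenvalues. Our second result shows that the conjecture holds with an explicit polynomial bound.

\begin{THM}\label{THM:B}
Let $\F$ be a foliation of degree $d\ge2$ on $\P^2$ with a rational first integral. Then $\delta(\F)<12(d^3-1)$. Consequently, this inequality holds for every foliation of degree $d\ge 2$ on $\P^2$ with a Liouvillian first integral.
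\end{THM}

The proof applies the Hodge index theorem after a base change which turns a line into sections. This is the method of the multisection inequality \cite[Theorem 3.1]{HLZ}, and Proposition \ref{P:hodge} is a variant of that inequality for pairs of sections. Two further ideas eliminate the dependence on the singularities. We compare each component of a fiber with a component of maximal multiplicity, so that all multiplicities cancel. We also work on the normalized graph of the pencil, a singular surface on which the relevant intersection numbers are bounded by Milnor numbers (Proposition \ref{P:milnor}).

\subsection{How far the bounds can be lowered}

\begin{THM}\label{THM:C}
For every odd $d\ge3$ there is a virtually transversely Euclidean foliation of degree $d$ on $\P^2$ which has exactly one irreducible invariant algebraic curve, and this curve has degree $2d$.
\end{THM}

Thus the best slope in the first part of Theorem \ref{THM:A} lies between $2$ and $6$, and the last assertion of that theorem fails without its hypothesis. We have not determined this slope. We do not know whether the exception at $d=4$ really occurs, nor whether Theorem \ref{THM:B} holds with a linear bound.

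\section{Transversely affine foliations}

\subsection{Conventions}
Our reference for foliations on surfaces is \cite{Brunella}. A foliation $\F$ of degree $d$ on $\P^2$ has canonical bundle $\KF=\mathcal O(d-1)$ and normal bundle $\NF=\mathcal O(d+2)$. The Milnor numbers $\mu_p$ of its singular points add up to $d^2+d+1$. We denote by $v\in H^0(\P^2,T\P^2\otimes\KF)$ a twisted vector field defining $\F$, and also, locally, a generator of $T\F$.

Let $\omega$ be a rational $1$-form defining $\F$. The foliation is \emph{transversely affine} if $\dd\omega=\omega\wedge\eta$ for some closed rational $1$-form $\eta$. If a generically finite pull-back of $\F$ has a rational first integral, then so does $\F$.

\subsection{Structure}
We use the structure theorem of \cite{CP,LPT} in the following form, see \cite[\S2.3 and \S4.3.1]{CLP}.

\begin{thm}\label{T:structure}
Let $\F$ be a transversely affine foliation on $\P^2$ which is not virtually transversely Euclidean. Then there are algebraically independent $x,y\in\C(\P^2)$ and $a,b\in\C(x)$ such that $\F$ is defined by $\dd y+(ay+b)\,\dd x$.
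\end{thm}

In these references $\F$ is the pull-back of a Riccati foliation with an invariant section. The base of the ruling is dominated by $\P^2$, hence rational, and one puts the section at $y=\infty$.

\section{Virtually transversely Euclidean foliations}\label{S:euclid}

Throughout this section $\F$ is a virtually transversely Euclidean foliation of degree $d\ge2$ on $\P^2$ without rational first integral, defined by a rational $1$-form $\omega$.

\subsection{Exponents}
By assumption $u_0\omega$ is closed for some $u_0\ne0$ in a finite extension of $K=\C(\P^2)$, that is, $\dd\omega=\omega\wedge \dd u_0/u_0$. Averaging this identity over the conjugates of $u_0$, we find a root $u$ of the norm of $u_0$ such that
\[
 \alpha=u\,\omega
\]
is closed. Let $m\ge1$ be minimal with $u^m\in K$, and put $\zeta=\exp(2\pi i/m)$. The extension $K(u)/K$ is cyclic of degree $m$, with a generator $\sigma$ such that $\sigma^*u=\zeta u$.

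The \emph{exponent} of an irreducible curve $C\subset\P^2$ is
\[
 w_C=1+\ord_C\omega+\tfrac1m\ord_C(u^m)\in\tfrac1m\Z .
\]
Near a general point of $C=\{z=0\}$, the form $\alpha$ is $z^{w_C-1}$ times a nowhere vanishing holomorphic $1$-form. Let $\SS$ be the finite set of curves with $w_C\ne1$. They are invariant because $\alpha$ is closed. Since $\omega$ is a rational section of the dual of $\NF$,
\begin{equation}\label{E:normal}
 \sum_{C\in\SS}(1-w_C)\deg C=d+2 .
\end{equation}
Let $\SS_+\subset\SS$ be the set of curves with $w_C>0$.

Choose a smooth projective model $Y$ of $K(u)$ such that $\sigma$ is an automorphism of $Y$, the map $Y\to\P^2$ is a morphism, and the polar locus $P$ of $\alpha$ has simple normal crossings. Let $\tilde C\subset Y$ be an irreducible curve dominating a curve $C\subset\P^2$, with ramification index $r$. If $C\notin\SS$, then $r=1$ and $\tilde C\not\subset P$. If $C\in\SS$, then $\alpha$ has order $rw_C-1$ along $\tilde C$, so $\tilde C\subset P$ if and only if $C\notin\SS_+$.

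\subsection{Logarithmic eigenforms}
Put $U=Y-P$. We recall from \cite{Deligne} that $H^1(U,\Q)$ carries a functorial mixed Hodge structure of types $(1,0)$, $(0,1)$ and $(1,1)$. The space $F^1$ is $H^0(Y,\Omega^1_Y(\log P))$, whose elements are closed, and the classes of weight one are those without residues. Let
\[
 H=\ker\Big(H^1(U,\Q)\longrightarrow\bigoplus H^1(\tilde C^\circ,\Q)\Big),
\]
where $\tilde C$ runs over the irreducible curves dominating a member of $\SS_+$, and $\tilde C^\circ$ is the smooth part of $\tilde C\cap U$. This is a mixed Hodge substructure, stable under $\sigma^*$.

For $t\in(\Z/m)^*$ let $H_t\subset H\otimes\C$ be the $\zeta^t$-eigenspace of $\sigma^*$, and put $V_t=F^1\cap H_t$. Let $\varepsilon_t$ be the dimension of the image of $H_t$ in the weight two quotient. Then
\begin{equation}\label{E:hodge}
 H_t=V_t+\overline{V_{-t}},\qquad \dim V_t+\dim V_{-t}=\dim H_t+\varepsilon_t .
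\end{equation}
A form in $V_t$ pulls back to zero on each $\tilde C^\circ$, because a logarithmic form on a curve is determined by its periods.

The class of $\alpha$ lies in $H_1$. It is nonzero, since a single-valued primitive of $\alpha$ would be a rational first integral. The spaces $H_t$ are Galois conjugate, so they are all nonzero. We set
\[
 \Phi=\{t\in(\Z/m)^*\ :\ V_t\not\subset\C\alpha\}.
\]
For $\lambda\in\Q$, let $\langle\lambda\rangle$ be the element of $(0,1]$ congruent to $\lambda$ modulo $\Z$.

\begin{lemma}\label{L:orders}
If $t\in\Phi$, then $\sum_{C\in\SS_+}\langle t\,w_C\rangle\deg C\le d-1$.
\end{lemma}
\begin{proof}
Take $\beta\in V_t-\C\alpha$. Then $\beta\wedge\alpha\ne0$, for otherwise $\beta/\alpha$ would be a nonconstant rational first integral. Represent $t$ by an integer and write $\beta=u^t\beta_0$, where $\beta_0$ is a rational $1$-form on $\P^2$. The contraction $\beta_0(v)$ is a nonzero rational section of $\KF$. Hence the numbers
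\[
 o_C=\ord_C\beta_0(v)+\tfrac tm\ord_C(u^m)
\]
satisfy $\sum_Co_C\deg C=d-1$ and $o_C\equiv t\,w_C \pmod\Z$. Moreover, $r\,o_C$ is the order of $\beta(v)$ along a curve $\tilde C$ dominating $C$ with ramification index $r$.

If $C\notin\SS$, the covering is unramified and $\beta$ is holomorphic at a general point of $\tilde C$, so $o_C\ge0$. If $C\in\SS$, choose coordinates $(s,z)$ at a general point of $C$ with $C=\{z=0\}$ and $v=\partial_s$. Then $(s,z^{1/r})$ are coordinates on $Y$, and $v$ lifts to a holomorphic vector field tangent to $\tilde C$. As $\beta$ is logarithmic, $o_C\ge0$ again. If $C\in\SS_+$, then $\beta(v)$ vanishes on $\tilde C$. Thus $o_C>0$, and therefore $o_C\ge\langle t\,w_C\rangle$.
\end{proof}

Let $\varphi$ denote Euler's function.

\begin{lemma}\label{L:Phi}
The following assertions hold.
\begin{enumerate}
\item If $t\in(\Z/m)^*$ and $t\ne\pm1$, then $t\in\Phi$ or $-t\in\Phi$.
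\item If neither $1$ nor $-1$ belongs to $\Phi$, then $\alpha$ is holomorphic and $\varphi(m)>2$.
\end{enumerate}
In particular $\Phi$ is not empty.
\end{lemma}
\begin{proof}
By \eqref{E:hodge} one of $V_t$ and $V_{-t}$ is nonzero. If $t\neq\pm1$, neither contains $\alpha$. This proves (1).

Suppose that $V_1$ and $V_{-1}$ are contained in $\C\alpha$. If $m>2$, then $V_{-1}=0$, and \eqref{E:hodge} gives $H_1=V_1=\C\alpha$ and $\varepsilon_1=0$. So $\alpha$ is logarithmic without residues, hence holomorphic. If $m\le2$, then \eqref{E:hodge} shows that $V_1=\C\alpha$, that $H_1$ is spanned by $[\alpha]$ and $[\overline\alpha]$, and that $\varepsilon_1=0$ when these classes are independent.

It remains to exclude $\varphi(m)\le2$. In that case the span of $[\alpha]$ and $[\overline\alpha]$ is $H_1+H_{-1}$, which is defined over $\Q$. If it has dimension one, the periods of the logarithmic form $\alpha$ lie in $c\Z$ for some $c\ne0$, and $\exp(2\pi i c^{-1}\int\alpha)$ is a rational first integral. If it has dimension two, $\alpha$ is holomorphic and its periods lie in a lattice $\Lambda\subset\C$. Then $\int\alpha$ defines a nonconstant morphism $Y\to\C/\Lambda$ which is constant on the leaves. Both conclusions contradict our assumptions.
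\end{proof}

\subsection{Synthesis}
We need one elementary fact about units.

\begin{lemma}\label{L:units}
For $q\ge7$ let $I_q\subset(\Z/q)^*$ be the set of units represented by an integer in $[q/6,5q/6]$. Then $I_8=\{\pm3\}$, $I_{10}=\{\pm3\}$, $I_{12}=\{\pm5\}$, and $\#I_q\ge4$ for all other $q$.
\end{lemma}
\begin{proof}
The three special cases are immediate. In the others it suffices to exhibit two integers in $[q/6,q/2)$ prime to $q$. For odd $q$ take $(q-1)/2$ and the power of $2$ lying in $[q/6,q/3)$. For $q\equiv2\pmod4$ take $q/2-2$ and $q/2-4$. For $q\equiv0\pmod8$ take $q/2-1$ and $q/4+1$. For $q\equiv4\pmod8$ take $q/2-1$ and $q/4+2$.
\end{proof}

\begin{thm}\label{T:euclid}
Either some curve in $\SS$ has degree at most $6(d-1)$, or $d=4$ and $\SS$ consists of a single curve, of degree $20$ and exponent $7/10$.
\end{thm}
\begin{proof}
Assume that all curves in $\SS$ have degree greater than $6(d-1)$. Since $d+2\le6(d-1)$, equation \eqref{E:normal} shows that $\SS_+$ is not empty. Fix $C\in\SS_+$ and write $w_C=a/q$ in lowest terms, so that $q$ divides $m$. By Lemma \ref{L:orders},
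\begin{equation}\label{E:small}
 \langle ta/q\rangle<1/6\qquad\text{for all } t\in\Phi .
\end{equation}
As $\Phi$ is not empty, $q\ge7$.

Let $J$ be the set of $t\in(\Z/m)^*$ such that $ta\bmod q$ lies in $I_q$. Reduction of units modulo $q$ is surjective, so $\#J=\#I_q\cdot\varphi(m)/\varphi(q)$. The set $J$ is stable under $t\mapsto-t$, and it is disjoint from $\Phi$ by \eqref{E:small}. Hence $J\subset\{\pm1\}$ by Lemma \ref{L:Phi}(1). Now Lemma \ref{L:units} gives $q\in\{8,10,12\}$, $\varphi(m)=\varphi(q)$ and $J=\{\pm1\}$. As $q$ is even and divides $m$, we get $m=q$. We also get $a\bmod m\in I_m$ and $\pm1\notin\Phi$. By Lemma \ref{L:Phi}(2) the form $\alpha$ is holomorphic, so $\SS=\SS_+$.

By Lemma \ref{L:orders} the total degree of $\SS$ is at most $m(d-1)\le12(d-1)$. Therefore $\SS=\{C\}$. Equation \eqref{E:normal} becomes $(m-a)\deg C=m(d+2)$. So $0<a<m$, and there is an integer $j\geq 1$ with
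\[
 \deg C=mj,\qquad d+2=(m-a)j .
\]
The inequality $\deg C>6(d-1)$ now reads $(5m-6a)j<18$. The possible values are
\[
\begin{array}{c|cccccc}
(m,a)&(8,3)&(8,5)&(10,3)&(10,7)&(12,5)&(12,7)\\ \hline
5m-6a&22&10&32&8&30&18
\end{array}
\]
Thus $(m,a,j)$ is $(8,5,1)$, $(10,7,1)$ or $(10,7,2)$. The first two give $d=1$. The last gives $d=4$ and $\deg C=20$.
\end{proof}

\section{Pull-backs of Riccati foliations}\label{S:riccati}

In this section $\F$ is a transversely affine foliation of degree $d$ on $\P^2$ which is not virtually transversely Euclidean. By Theorem \ref{T:structure} it is defined by
\[
 \omega=\dd y+(ay+b)\,\dd x,\qquad\text{and}\qquad \dd\omega=\omega\wedge\eta \quad\text{with}\quad \eta=a\,\dd x .
\]
We also regard $\omega=0$ as a linear differential equation for $y$ on $\P^1$. Its local solutions form an affine line directed by $1/E$, where $E=\exp\int a\,\dd x$.

\subsection{Tangencies with the pencil}
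Let $N$ be the degree of the pencil $x:\P^2\dashrightarrow\P^1$. The contraction of $\dd x$ with $v$ is a nonzero section of $\mathcal O(d-1+2N)$. Let $T$ be its divisor. For $q\in\P^1$ write the corresponding member of the pencil as $\sum m_CC$, and put
\[
 \tau_q=\min_C \frac{\ord_CT}{m_C}.
\]
Comparing degrees, we obtain
\begin{equation}\label{E:tau}
 \Big(\sum_q\tau_q-2\Big)N\le d-1 .
\end{equation}
Let $k_q$ be the order of the pole of $a\,\dd x$ at $q$. We call $q$ \emph{essential} if $k_q\ge2$, or if $k_q=1$ and the residue is not rational.

\begin{lemma}\label{L:essential}
If $q$ is essential, then the member over $q$ is invariant and $\tau_q\ge k_q$.
\end{lemma}
\begin{proof}
Let $C$ be a component of this member. Near a general point of $C$ write $\omega=g\omega_1$, with $g$ meromorphic and $\omega_1$ holomorphic and nowhere zero. Then $\dd\omega_1=\omega_1\wedge(\eta+\dd g/g)$. Contracting with $v$ shows that $\eta(v)+v(g)/g$ is holomorphic.

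If $C$ were not invariant, the restriction of $\eta$ to a general leaf crossing $C$ would have at most a simple pole, with integral residue. This is impossible because $q$ is essential. So $C$ is invariant. It follows that $v(g)/g$ is holomorphic, and hence so is $\eta(v)$. This means that $\ord_CT\ge k_qm_C$.
\end{proof}

\begin{lemma}\label{L:apparent}
If $\tau_q<1/2$, then all solutions of the linear equation are meromorphic at $q$.
\end{lemma}
\begin{proof}
We always have $\ord_CT\ge m_C-1$. So some component $C$ over $q$ has $m_C=1$ and $\ord_CT=0$. Near a general point of $C$, the map $x$ identifies each local leaf with a neighborhood of $q$, and the restriction of $y$ to a general leaf is a meromorphic solution. Since $x$ and $y$ are independent, we obtain two distinct solutions in this way. They span the affine line of all solutions.
\end{proof}

\subsection{Bounds}

\begin{thm}\label{T:riccati}
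The pencil $x$ has an invariant member, and $N\le2(d-1)$.
\end{thm}
\begin{proof}
If there were no essential point, $E$ would be algebraic. Since $E\omega$ is closed, this is excluded. So there is an invariant member by Lemma \ref{L:essential}. By the residue theorem, the sum of the $k_q$ over the essential points is at least $2$.

In view of \eqref{E:tau} it is enough to prove that $\sum\tau_q\ge5/2$. Assume the contrary. By Lemmas \ref{L:essential} and \ref{L:apparent}, the sum of the $k_q$ over the essential points equals $2$, and all solutions are meromorphic at every other point. We claim that there is a rational solution $y_0$.

Suppose first that there are two essential points, say $0$ and $\infty$. The monodromy is generated by one affine transformation. Its linear part is not $1$, because the residue at $0$ is irrational. Its fixed point is a meromorphic solution $y_0$ on $\C^*$. As $a\,\dd x$ has simple poles at $0$ and $\infty$, variation of constants shows that $y_0$ has moderate growth there. So $y_0$ is rational.

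Suppose now that $\infty$ is the only essential point, with $k_\infty=2$. As $E$ is meromorphic on $\C$, we have $E=R(x)e^{cx}$ with $R$ rational and $c\ne0$. Solutions satisfy $(Ey)'=-bE$, so $bRe^{cx}\dd x$ has no residues in $\C$. Partial fractions and integration by parts give a rational function $S$ such that $bRe^{cx}-(Se^{cx})'$ has the form $e^{cx}\sum c_j/(x-q_j)$. The absence of residues forces all $c_j$ to vanish. Then $y_0=-S/R$ is a rational solution.

In both cases $\F$ is defined by the closed rational $1$-form
\[
 \frac{\omega}{y-y_0}=\frac{\dd(y-y_0)}{y-y_0}+a\,\dd x,
\]
which is a contradiction.
\end{proof}

\section{Algebraically integrable foliations}\label{S:pencils}

In this section $\F$ is a foliation of degree $d\ge2$ with a rational first integral. By Stein factorization it is defined by a pencil $f:\P^2\dashrightarrow\P^1$ with irreducible general member. Let $n$ be the degree of the pencil. We write the member over $q\in\P^1$ as
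\[
 F_q=\sum_im_iC_i,\qquad n_i=\deg C_i,\qquad r_q=\sum_in_i ,
\]
leaving the dependence of $m_i$, $C_i$ and $n_i$ on $q$ implicit. We call $F_q$ \emph{reducible} if its support is. In that case we number its components so that $C_0$ has \emph{maximal multiplicity}.

\subsection{Reducible members}
If $f=G_0/G_1$, the form $G_1\dd G_0-G_0\dd G_1$ is a section of $\Omega^1_{\P^2}(2n)$ with zero divisor $\sum_q\sum_i(m_i-1)C_i$. This gives Darboux's formula: if the finite set $S\subset\P^1$ contains all $q$ for which $F_q$ is not reduced, then
\begin{equation}\label{E:darboux}
 \sum_{q\in S}r_q=(\#S-2)\,n+d+2 .
\end{equation}

We also use a classical theorem of Halphen: \emph{at most two members are multiples $mC$, $m\ge2$, of an irreducible curve, and if there are two, their multiplicities are coprime.} Let us recall the reason. Otherwise there would be a connected Galois covering of $\P^1$ of degree greater than one, branched only at the corresponding points, with ramification indices dividing the multiplicities. For three points this follows from the residual finiteness of triangle groups. The normalized pull-back of this covering is \'etale over the complement of the base points, which is simply connected. So $f$ would factor through the covering, and its general member would be reducible.

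\begin{lemma}\label{L:large}
Either $\delta(\F)\le(d+2)/2$, or the sum of the $r_q$ over the reducible members is at least $n/6+d+2$.
\end{lemma}
\begin{proof}
If at most two members are not reduced, apply \eqref{E:darboux} to a set $S$ with two elements. Otherwise apply it to the set of non-reduced members. The right-hand side is then at least $n+d+2$, and by Halphen's theorem the members with irreducible support contribute at most $n/2+n/3$ to the left-hand side.
\end{proof}

\subsection{The normalized graph}
Let $X$ be the normalization of the graph of $f$ in $\P^2\times\P^1$, with projections $\pi:X\to\P^2$ and $f:X\to\P^1$. No curve is contracted by both. So the fiber of $X$ over $q$ is $\sum m_iC_i$, where we keep the name $C_i$ for the strict transform. This fiber is connected. A normal surface with a birational morphism to a smooth surface has rational singularities, and is therefore $\Q$-factorial \cite[Propositions 1.2 and 17.1]{Lipman}.

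For a component $C_i$ of a reducible member, we define an intersection number on $X$:
\[
 k_i=C_i\cdot\sum_{j\ne i}C_j\in\Q_{>0}.
\]
Since $C_i$ is orthogonal to the fiber and $m_0$ is maximal,
\begin{equation}\label{E:self}
 0<-m_iC_i^2=\sum_{j\ne i}m_j\,C_i\cdot C_j\le m_0k_i .
\end{equation}

\begin{prop}\label{P:hodge}
We have
\[
 \sum_{F_q\text{ reducible}}\ \sum_{i\ne0}\frac{n_0n_i}{k_i}\le n(d-1)+1 .
\]
\end{prop}
\begin{proof}
Let $L$ be a general line. It avoids $\sing(\F)$, so we can view it in $X$, and it meets the supports of the reducible and of the non-reduced members transversely. Let $B\to\P^1$ be the Galois closure of $f|_L$. Denote its degree by $N$ and its ramification index over $q$ by $e_q$. Let $Y$ be the minimal resolution of the normalization of $X\times_{\P^1}B$, with projections $g:Y\to X$ and $h:Y\to B$.

Near a point of $L$ there are coordinates $(s,z)$ in which $f$ is $z^m$, and $m$ divides the corresponding index $e_q$. The base change $z^m=t^{e_q}$ normalizes to the disjoint smooth sheets $z=\xi t^{e_q/m}$, $\xi^m=1$, each with coordinates $(s,t)$. Thus, over a neighborhood of $L$, the map $g$ is finite, $h$ is a submersion, and $T_{Y/B}\simeq g^*T\F$. The $n$ morphisms $B\to L$ over $\P^1$ give sections $\Gamma_1,\dots,\Gamma_n$ of $h$ with $g^*L=\sum\Gamma_a$. Each of them has degree $N/n$ over $L$, so $\Gamma_a^2=-(d-1)N/n$; compare \cite[Lemma 2.2]{HLZ}. As $(g^*L)^2=N$, we get
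\begin{equation}\label{E:total}
 -\sum_{a<a'}(\Gamma_a-\Gamma_{a'})^2=(g^*L)^2-n\sum_a\Gamma_a^2=N\big(n(d-1)+1\big).
\end{equation}

Let $b\in B$ lie over a point $q$ with $F_q$ reducible. Let $D_{b,i}$ be the part of the $\Q$-divisor $g^*C_i$ supported on $h^{-1}(b)$. Then $g_*D_{b,i}=e_qC_i$, and the projection formula gives
\[
 D_{b,i}^2=e_qC_i^2,\qquad g^*L\cdot D_{b,i}=e_qn_i .
\]
The point $g(\Gamma_a\cap h^{-1}(b))$ lies on exactly one component of $F_q$. If this component is $C_i$, we say that $\Gamma_a$ \emph{meets $C_i$ at $b$}. By the local description, $\Gamma_a\cdot D_{b,i}$ equals $e_q/m_i$ in that case, and is zero otherwise. Hence exactly $m_in_i$ sections meet $C_i$ at $b$.

For $i\ne0$, say that the pair $\{a,a'\}$ has \emph{type $i$ at $b$} if one of its sections meets $C_0$ at $b$ and the other meets $C_i$. A pair has at most one type at $b$, and there are $m_0n_0m_in_i$ pairs of type $i$ at $b$.

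Fix a pair. The divisors $\Gamma_a-\Gamma_{a'}$ and $D_{b,i}$ are orthogonal to a fiber of $h$. By the Hodge index theorem, the intersection form is negative semi-definite on the orthogonal of a fiber. Divisors $D_{b,i}$ over distinct points $b$ are mutually orthogonal. Summing over the $(b,i)$ such that our pair has type $i$ at $b$, and using \eqref{E:self}, we obtain
\[
 -(\Gamma_a-\Gamma_{a'})^2\ \ge\ \sum_{(b,i)}\frac{\big((\Gamma_a-\Gamma_{a'})\cdot D_{b,i}\big)^2}{-D_{b,i}^2}
 \ =\ \sum_{(b,i)}\frac{e_q}{-m_i^2C_i^2}\ \ge\ \sum_{(b,i)}\frac{e_q}{m_0m_ik_i}.
\]
Now add these inequalities over all pairs. There are $N/e_q$ points $b$ over $q$, so the right-hand sides add up to $N\sum_q\sum_{i\ne0}n_0n_i/k_i$. We conclude by \eqref{E:total}.
\end{proof}

\begin{remark}
A general pencil of conics has $n=d=2$ and three pairs of lines, each with $k_i=1$. It gives equality in Proposition \ref{P:hodge}.
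\end{remark}

\subsection{Intersection numbers and Milnor numbers}
In the plane, two components of a member can meet with arbitrarily large multiplicity at a base point, even for fixed $d$. On $X$ this does not happen.

\begin{prop}\label{P:milnor}
For every component $C_i$ of a reducible member, $k_i\le d^2+d+1$.
\end{prop}
\begin{proof}
Put $C=C_i$ and $C'=\sum_{j\ne i}C_j$. The points of $C\cap C'\subset X$ lie over $\sing(\F)$. So it suffices to prove, for each $p\in\sing(\F)$, that
\begin{equation}\label{E:local}
 \sum_{z\in\pi^{-1}(p)}(C\cdot C')_z\le\mu_p .
\end{equation}
Choose affine coordinates $(x,y)$ centered at $p$ whose axes are not invariant. Let $\omega=a\,\dd x+b\,\dd y$ define $\F$, with $a$ and $b$ coprime polynomials. Let $P$ and $P'$ be the strict transforms on $X$ of the divisors of $b$ and $a$. By the projection formula,
\[
 \sum_{z\in\pi^{-1}(p)}(P\cdot P')_z\le\dim\mathcal O_{\P^2,p}/(a,b)=\mu_p ,
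\]
because $\pi^*\operatorname{div}(a)-P'$ is effective and has no component in common with $P$. We will show that $(C\cdot C')_z\le(P\cdot P')_z$ for every $z\in C\cap C'$ over $p$. From now on we work near such a point $z$.

We may assume that $q=0$. Consider the rational $2$-form
\[
 \Omega=\frac{\dd f}{f}\wedge\frac{\dd x}{x},
\]
and let $\Delta$ be the reduced zero divisor of $x\circ\pi$. The components of $\Delta$ are exceptional curves and possibly the strict transform of $\{x=0\}$. The function $f$ is nonconstant on each of them, so $\Omega$ has a pole of order exactly one along each. The order of $\Omega$ along any other curve through $z$ can be computed in the plane. There $\dd f/f=G\omega$, where the rational function $G$ has simple poles along the components of $F_0$. Its remaining zeros and poles lie in other members, whose strict transforms miss $z$. As $\omega\wedge\dd x=-b\,\dd x\wedge\dd y$, we find
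\begin{equation}\label{E:div}
 \operatorname{div}\Omega=P-C-C'-\Delta .
\end{equation}

Take $r\ge1$ sufficiently divisible. Let $g_j$ and $\ell$ be local equations of $rC_j$ and $r\Delta$, and let $\theta$ generate $\mathcal O_X(rK_X)$ at $z$. Put $g=g_i$ and $g'=\prod_{j\ne i}g_j$. Since $f^r$ is a unit times $\prod g_j^{m_j}$, we can write $\Omega=\Omega_1+\Omega_2$, where
\[
 \Omega_1=\frac{m_i}{r}\,\frac{\dd g}{g}\wedge\frac{\dd x}{x}
\]
has at most simple poles on $C+\Delta$, and $\Omega_2$ has at most simple poles on $C'+\Delta$. By normality, the functions
\[
 \psi_1=g\,\ell\,\Omega_1^{\otimes r}/\theta,\qquad \psi_2=g'\ell\,\Omega_2^{\otimes r}/\theta
\]
are regular at $z$. By \eqref{E:div}, the function $\psi=gg'\ell\,\Omega^{\otimes r}/\theta$ is a local equation of $rP$. The triangle inequality gives
\[
 |\psi|^{1/r}\le|g'\psi_1|^{1/r}+|g\psi_2|^{1/r},
\]
so $|\psi|$ is bounded near $z$ by a constant times $|g|+|g'|$. By \cite[Th\'eor\`eme 2.1]{LJT}, this means that $\psi$ is integral over the ideal $(g,g')$. Exchanging $x$ and $y$, we see that the same holds for a local equation $\psi'$ of $rP'$.

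An ideal and its integral closure have the same Hilbert--Samuel multiplicity \cite[Proposition 11.2.1]{HS}. Therefore
\[
 r^2(P\cdot P')_z=e(\psi,\psi')\ge e(g,g')=r^2(C\cdot C')_z .
\]
This proves \eqref{E:local}.
\end{proof}

\section{Existence of invariant curves of small degree}

\subsection{Proof of Theorem \ref{THM:A}}
By Singer's theorem $\F$ is transversely affine. If it is virtually transversely Euclidean, we apply Theorem \ref{T:euclid}. If it is not, Theorem \ref{T:riccati} provides an invariant curve of degree at most $2(d-1)$. \qed

\subsection{Proof of Theorem \ref{THM:B}}
We keep the notation of Section \ref{S:pencils} and write $\delta=\delta(\F)$. We may assume that $\delta>(d+2)/2$. For a reducible member, the numbers $n_0$ and $r_q-n_0$ are both at least $\delta$, and one of them is at least $r_q/2$. Hence $n_0(r_q-n_0)\ge\delta r_q/2$. Lemma \ref{L:large} and Propositions \ref{P:hodge} and \ref{P:milnor} now give
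\[
 \frac\delta2\Big(\frac n6+d+2\Big)\le\sum_{F_q\text{ reducible}}\ \sum_{i\ne0}n_0n_i\le(d^2+d+1)\big(n(d-1)+1\big).
\]
Since $n(d-1)+1<6(d-1)(n/6+d+2)$, we conclude that
\[
 \delta<12(d-1)(d^2+d+1)=12(d^3-1).
\]
The last assertion of the theorem follows from this and Theorem \ref{THM:A}. \qed

\section{Foliations with a single invariant curve}

We now prove Theorem \ref{THM:C}. Fix an odd integer $d\ge3$. We will use a curve whose equation can be written in two ways as a square plus a $d$-th power. The link between such decompositions and holomorphic forms on cyclic coverings goes back to Zariski's work on cuspidal sextics; see \cite{CAL}.

\subsection{The curve}
Let $(x:y:z)$ be homogeneous coordinates, and let $Q(x,y)$ be a general quadratic form. Put $B_1=z^2+Q(x,y)$ and $B_2=B_1+xy$. Split the $d-1$ factors $B_2-\xi B_1$, where $\xi^d=1$ and $\xi\ne1$, into two groups of equal size, with products $M_1$ and $M_2$. Then $B_2^d-B_1^d=xyM_1M_2$. Set
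\[
 A_1=\tfrac12(xM_1+yM_2),\qquad A_2=\tfrac12(xM_1-yM_2),\qquad G=A_1^2+B_1^d=A_2^2+B_2^d .
\]
The polynomial $G$ has degree $2d$.

\begin{lemma}\label{L:curve}
The polynomial $G$ is irreducible, and $G/B_1^d$ is not constant on the line $\{z=0\}$. The functions $G/B_1^d$ and $G/B_2^d$ are algebraically independent.
\end{lemma}
\begin{proof}
We have $G=G_0(x,y,B_1)$, where $G_0$ is weighted homogeneous, independent of $Q$, and divisible neither by $x$ nor by $y$. Put $s=x/y$ and $t=B_1/(xy)$. Then $M_i=(xy)^{(d-1)/2}\nu_i(t)$, where $\nu_1,\nu_2$ are coprime polynomials with product $(t+1)^d-t^d$, and
\[
 \frac{4sG}{(xy)^d}=\nu_1^2s^2+2\big(t^d+(t+1)^d\big)s+\nu_2^2 .
\]
The discriminant of the right-hand side with respect to $s$ is $16\,t^d(t+1)^d$, which is not a square. So $G_0$ is irreducible.

The map $(x:y:B_1)$ presents $\P^2$ as a double covering of $\P(1,1,2)$, ramified along $\{z=0\}$. By Bertini's theorem, for general $Q$ the branch curve meets $\{G_0=0\}$ transversely. Hence $G$ is irreducible, and its restriction to $\{z=0\}$ has a simple zero. So this restriction is not a constant multiple of $Q^d$. Finally, the quotient of $G/B_1^d$ by $G/B_2^d$ is $(1+1/t)^d$, while $G/B_1^d$ depends on $s$.
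\end{proof}

\subsection{Proof of Theorem \ref{THM:C}}
Let $\omega_i=2B_i\,\dd A_i-d\,A_i\,\dd B_i$ for $i=1,2$. These are sections of $\Omega^1_{\P^2}(d+2)$, with first integrals $G/B_i^d$. By Lemma \ref{L:curve}, $\omega_1\wedge\omega_2$ is a nonzero section of $\mathcal O(2d+1)$. It vanishes on $\{G=0\}$, which is invariant under both forms. It also vanishes on $\{z=0\}$, because both forms are pulled back from $\P(1,1,2)$. Comparing degrees, its divisor is that of $zG$.

Let $\mathcal C$ be the smooth projective model of the curve $\eta^2+\xi^d=1$. The form $\gamma=\dd\xi/\eta$ is holomorphic on $\mathcal C$. On a smooth projective model $Y$ of the covering $w^{2d}=G$ we have morphisms
\[
 \phi_i=\big(B_i/w^2,\ A_i/w^d\big):Y\longrightarrow\mathcal C,\qquad\text{with}\qquad \phi_i^*\gamma=-\frac{\omega_i}{d\,w^{d+2}} .
\]
Choose $c\in\C$ such that $-c$ is not a quotient of two periods of $\gamma$. This excludes only countably many values. The foliation $\F$ defined by $\omega=\omega_1+c\,\omega_2$ is virtually transversely Euclidean, since $\phi_1^*\gamma+c\,\phi_2^*\gamma$ is closed.

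Suppose that $\omega$ pulls back to zero on an irreducible curve $\Gamma$ other than $\{G=0\}$. Let $\tilde\Gamma$ be the normalization of a curve in $Y$ dominating $\Gamma$. On $\tilde\Gamma$ we have $\phi_1^*\gamma=-c\,\phi_2^*\gamma$. By the choice of $c$, all periods of these holomorphic forms on $\tilde\Gamma$ vanish, so both forms are zero there. Thus $\omega_1$ and $\omega_2$ both pull back to zero on $\Gamma$, and $\omega_1\wedge\omega_2$ vanishes along $\Gamma$. Hence $\Gamma=\{z=0\}$ and $G/B_1^d$ is constant on it, contrary to Lemma \ref{L:curve}.

The coefficients of $\omega$ have degree $d+1<2d$, so they are not all divisible by $G$. It follows that $\omega$ has isolated zeros. Therefore $\F$ has degree $d$, and $\{G=0\}$ is its only irreducible invariant algebraic curve. \qed

\end{document}
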